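\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[top=1in, left=1.1in, right=1.1in, bottom=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{%
 \def\rep@title{#2 \ref{##1}}%
 \begin{rep@theorem}\itshape}%
 {\end{rep@theorem}}}
\makeatother
\newreptheorem{theorem}{Theorem}
\newreptheorem{corollary}{Corollary}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\cl}{cl}

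\begin{document}

\title{Generalized Property R fails in $S^1\times S^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Generalized Property R fails in $\#^k(S^1\times S^2)$ for every $k\geq 1$, and more generally in every closed, orientable three-manifold with positive first Betti number. The counterexamples arise from three-generator, two-relator presentations of $\Z$ that are not Andrews-Curtis equivalent to the trivial one. As an application, we find trisections of $S^1\times S^3$ that remain non-standard after any number of 2--stabilizations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Surgery on a $c$--component unlink in a three-manifold $Y$ adds $c$ copies of $S^1\times S^2$ to $Y$, and so does surgery on any link obtained from the unlink by handleslides. Generalized Property R asserts that no other link has this effect.

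\begin{definition}\label{def:R}
Let $Y$ be a closed, connected, oriented three-manifold. A $c$--component framed link $L\subset Y$ is an \emph{R-link} if surgery on $L$ yields $Y\#(\#^c(S^1\times S^2))$. We say that $Y$ has \emph{Generalized Property R} if every R-link in $Y$ is handleslide equivalent to an unlink.
\end{definition}

The Generalized Property R Conjecture \cite[Problem 1.82]{kirby} is the case $Y=S^3$. For knots, the assertion is true in $S^3$ by a theorem of Gabai \cite{gabai}. It is also true for knots in $\#^k(S^1\times S^2)$ \cite[Theorem 5.1]{msz}, and Ni proved a version for null-homotopic knots in arbitrary three-manifolds \cite{ni}.

For links, Meier, Schirmer, and Zupan studied the problem in the manifolds $\#^k(S^1\times S^2)$, $k\geq0$, which are the ones that carry the 2--handles of a closed four-manifold. Using trisections, they showed that R-links of small tunnel number in these manifolds become trivial once enough unknots have been added \cite[Corollary 1.3]{msz}. In general, counterexamples are expected, and candidates in $S^3$ appear in \cite{gst,mz:square}. The obstruction proposed there is the Andrews-Curtis class of a group presentation, which has not been shown to be nontrivial for any of the candidates. Recently, Lidman, Oliveira-Smith, and Zupan disproved a homological variant of the conjecture \cite{loz}. Their obstruction depends only on the surgered manifold, so it does not apply to R-links.

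Our main result settles the problem in $\#^k(S^1\times S^2)$ for every $k\geq 1$.

\begin{theorem}\label{thm:main}
Let $Y$ be a closed, connected, oriented three-manifold with $b_1(Y)>0$, such as $\#^k(S^1\times S^2)$ with $k\geq1$. Then $Y$ contains two-component R-links $L_q$, indexed by the odd primes $q$, with the following properties.
\begin{enumerate}
\item No $L_q$ is handleslide equivalent to the unlink, and no two are handleslide equivalent to each other.
\item The split union of $L_q$ with one 0--framed unknot is handleslide equivalent to the three-component unlink.
\end{enumerate}
\end{theorem}

Thus, Generalized Property R fails in $S^1\times S^2$ with the least possible number of components, and a link can satisfy the stable version of the property introduced in \cite{msz} without satisfying the original one. The case $Y=S^3$ is not covered by our methods and remains open.

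The obstruction is the one proposed in \cite{gst}, and the main work is to show that it does not vanish. The simplest instance is the following counterexample to the Andrews-Curtis Conjecture with the trivial group replaced by $\Z$.

\begin{theorem}\label{thm:AC}
Let $z$ stand for the word $u[x,y]u^{-1}$. Then
$$\langle u,x,y \,|\, (x^2z)^2y^{-1},\ (xz)^3y^{-1}\rangle$$
is a presentation of $\Z$ that cannot be transformed into $\langle u,x,y\,|\,x,y\rangle$ by Andrews-Curtis moves and automorphisms of the free group.
\end{theorem}

To prove this, we pass to the infinite cyclic cover, impose only those lifts of the relators that lie in a half-space, and take the largest locally indicable quotient. Andrews-Curtis moves change this ``half-space quotient'' through a sequence of one-relator steps. The Freiheitssatz of Brodski\u{\i} and Howie \cite{brodskii,howie:pairs,howie:LI} shows that each step either preserves everything built so far or undoes the previous step. As a result, a trefoil group survives every sequence of moves, while the half-space quotient of the trivial presentation is free.

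The argument is a nonabelian counterpart of the degree and tree arguments used by Nagao, Cohn, and Bachmuth and Mochizuki to study elementary $2\times2$ matrices over polynomial and Laurent polynomial rings \cite{nagao,cohn,bm}. The examples, which become trivial after one stabilization, are modeled on Cohn's non-elementary matrix \cite{cohn} and on the stable tameness of Nagata's automorphism \cite{smith}.

In \cite[Section 6]{msz}, it is suggested that $S^4$ should have trisections that stay non-standard along an infinite sequence of stabilizations. We show that this happens for $S^1\times S^3$.

\begin{corollary}\label{coro:tri}
For every $k\geq1$, the manifold $\#^k(S^1\times S^3)$ admits a trisection $\T$ such that neither $\T$ nor any trisection obtained from $\T$ by 2--stabilizations is standard.
\end{corollary}

The Nielsen classes used by Islambouli to distinguish trisections \cite{islambouli} cannot detect this, since the fundamental group is free.

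\subsection*{Conventions}

All manifolds are smooth and oriented, and all framings are integral. An \emph{unlink} is the boundary of a union of disjoint disks, with the framing given by the disks. Handleslide equivalence includes isotopy. We write $[a,b]=aba^{-1}b^{-1}$, we let $F(S)$ denote the free group on $S$, and we let $\nc{S}$ denote the normal closure of $S$. See \cite{gs} for handle theory and \cite{ls,serre} for free products and amalgams.

\section{Handleslides and presentations}\label{sec:slides}

In this section, we recall how a framed link determines an Andrews-Curtis class \cite{ac,gst}.

\begin{definition}
An \emph{Andrews-Curtis move} on a tuple $(r_1,\dots,r_n)$ of elements of a group $\Pi$ permutes the entries, inverts an entry, conjugates an entry by an element of $\Pi$, or replaces $r_i$ with $r_ir_j$ for some $j\neq i$. Tuples related by a sequence of such moves are \emph{AC-equivalent}. A pair $(r_1,r_2)$ is \emph{primitive} if it is a basis for a free factor of $\Pi$ that is free of rank two.
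\end{definition}

Homomorphisms preserve AC-equivalence, and multiplying an entry by any element of the normal closure of the other entries does not change the AC-equivalence class.

Let $L$ be a two-component framed link in $Y$, and let $Y_L$ be the result of surgery. The belt circles of the 2--handles in the trace of the surgery form the \emph{dual link} $L^*\subset Y_L$. Its components determine a pair $r(L)$ in $\pi_1(Y_L)$, well-defined up to order, conjugation, and inversion. If $L$ is null-homotopic, then the trace has fundamental group $\pi_1(Y)$, so every homomorphism $\phi\colon\pi_1(Y)\to\Z$ induces one on $\pi_1(Y_L)$. We denote it by $\phi$ as well, and we note that it kills $r(L)$.

\begin{lemma}\label{lem:slides}
Suppose that $L$ and $L'$ are null-homotopic and handleslide equivalent. Then there is an isomorphism $\pi_1(Y_L)\to\pi_1(Y_{L'})$ that respects $\phi$ and takes $r(L)$ to a pair AC-equivalent to $r(L')$. If $L'$ is the unlink, then $r(L')$ may be taken to be primitive.
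\end{lemma}

\begin{proof}
A handleslide does not change the trace relative to $Y$. When the trace is turned upside down, a slide of $L_1$ over $L_2$ becomes a slide of $L_2^*$ over $L_1^*$, which multiplies one entry of $r(L)$ by a conjugate of the other or of its inverse. The dual of the unlink consists of a circle $S^1\times\{\mathrm{pt}\}$ in each of the two new summands.
\end{proof}

To treat all $Y$ at once, we simplify the fundamental group. A finitely generated group $\Pi$ has a Grushko decomposition $H_1*\cdots*H_m*F$, where $F$ is free and the $H_i$ are nontrivial, freely indecomposable, and not infinite cyclic. The $H_i$ are unique up to order and conjugacy. Let $\overline\Pi$ be the quotient of $\Pi$ in which each $H_i$ is replaced by its torsion-free abelianization. Then $\overline\Pi$ is a free product of free abelian groups, isomorphisms and homomorphisms to $\Z$ descend to it, and
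$$\overline{G*F(x,y)}=\overline G*F(x,y).$$
In particular, primitive pairs in $\Pi$ map to primitive pairs in $\overline\Pi$. If $\Pi$ is free, then $\overline\Pi=\Pi$, so this device is not needed when $Y=\#^k(S^1\times S^2)$.

\section{Locally indicable groups}\label{sec:LI}

\begin{definition}
A group is \emph{locally indicable} if each of its nontrivial, finitely generated subgroups surjects onto $\Z$.
\end{definition}

Free groups and free abelian groups are locally indicable, and the class is closed under subgroups, arbitrary direct products, and free products. We will use the following theorem of Brodski\u{\i} and Howie.

\begin{theorem}\label{thm:BH}\cite{brodskii,howie:pairs,howie:LI}
Let $A$ and $A'$ be locally indicable groups, and suppose that $w\in A*A'$ is not conjugate into either factor. Then $A$ and $A'$ embed in $(A*A')/\nc{w}$. If $w$ is not a proper power, then this quotient is locally indicable.
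\end{theorem}

\begin{lemma}\label{lem:frei}
Let $A$ be locally indicable, let $F$ be free, and suppose that $w\in A*F$ is not conjugate into $A$. Then there is a homomorphism from $A*F$ to a locally indicable group that kills $w$ and is injective on $A$.
\end{lemma}

\begin{proof}
If $w$ is conjugate into $F$, use the retraction onto $A$. Otherwise, $w$ has cyclically reduced length at least two, so it is a power of an element $w_0$ that is not a proper power and is not conjugate into a factor. Apply Theorem \ref{thm:BH} to $w_0$.
\end{proof}

\begin{definition}
A normal subgroup $N$ of a group $Q$ is \emph{closed} if $Q/N$ is locally indicable. The \emph{closure} $\cl(S)$ of a subset $S\subset Q$ is the intersection of all closed normal subgroups that contain $S$.
\end{definition}

The quotient $Q/\cl(S)$ embeds in a product of locally indicable groups, so $\cl(S)$ is closed. We abbreviate $\cl(N\cup\{\rho\})$ to $\cl(N,\rho)$, and similarly for two elements.

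\section{Half-space quotients}\label{sec:half}

In this section, we introduce half-space quotients and show that Andrews-Curtis moves cannot destroy certain of their subgroups.

Fix a free product $G$ of finitely generated free abelian groups, a surjection $\phi\colon G\to\Z$, and an element $u\in G$ with $\phi(u)=1$. The essential case is $G=\langle u\rangle$. Let $\Pi=G*F(x,y)$, and extend $\phi$ by $\phi(x)=\phi(y)=0$. The centralizer of each nontrivial element of $\Pi$ is abelian.

Let $Q$ be the kernel of $\phi$ in $\Pi$, let $B=Q\cap G$, and let $\tau$ be the automorphism $w\mapsto uwu^{-1}$ of $Q$. Writing $x_i=\tau^ix$, $y_i=\tau^iy$, and $F_i=F(x_i,y_i)$, we have
\begin{equation}\label{eq:Q}
Q=B*\cdots*F_{-1}*F_0*F_1*\cdots.
\end{equation}
Let $Q_d$ be generated by $B$ and the $F_i$ with $i\leq d$, and let $Q^d$ be the free group generated by the $F_i$ with $i>d$. Then $Q=Q_d*Q^d$ and $\tau Q_d=Q_{d+1}$. In this section, closures and normal closures are taken in $Q$.

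\begin{definition}
For a pair $r=(r_1,r_2)$ in $Q$ and integers $a$ and $b$, let
$$N_r(a,b)=\cl\{\tau^ir_1,\ \tau^jr_2 \,:\, i\leq a,\ j\leq b\}.$$
The \emph{half-space quotient} of $r$ is the group $\Gamma(r)=Q/N_r(0,0)$.
\end{definition}

Since $N_r(0,0)$ is the closure of the elements $fr_if^{-1}$ with $\phi(f)\leq0$, the group $\Gamma(r)$ depends only on $\Pi$, $\phi$, and $r$. It does not depend on $u$ or on the splitting of $\Pi$.

\begin{lemma}\label{lem:prim}
If $r$ is a pair in $Q$ that is primitive in $\Pi$, then $\Gamma(r)$ embeds in $\Pi$.
\end{lemma}

\begin{proof}
Write $\Pi=G'*F(r_1,r_2)$, and form the decomposition (\ref{eq:Q}) for this splitting. Killing the conjugates $fr_if^{-1}$ with $\phi(f)\leq 0$ kills precisely the factors $F_i$ with $i\leq0$. What remains is a free factor of $Q$. It is locally indicable, so it equals $\Gamma(r)$.
\end{proof}

\begin{definition}
A closed subgroup $N$ of $Q$ has \emph{height at most $d$} if $N=\nc{N\cap Q_d}$. A pair $(M,N)$ of closed subgroups \emph{rises at level $d$} if the following conditions hold:
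\begin{itemize}
\item $M$ has height at most $d-1$, and $N$ has height at most $d$;
\item $M\neq N$; and
\item $M\cap Q_{d-1}=N\cap Q_{d-1}$.
\end{itemize}
\end{definition}

If $N$ has height at most $d$, then $Q/N=\big(Q_d/(N\cap Q_d)\big)*Q^d$. Moreover, the closure of any subset $S$ of $Q_d$ has height at most $d$. To see this, let $S'$ be the closure of $S$ in the group $Q_d$. Every closed subgroup of $Q$ that contains $S$ contains $S'$, and $Q/\nc{S'}=(Q_d/S')*Q^d$ is locally indicable, so $\cl(S)=\nc{S'}$.

\begin{lemma}\label{lem:one}
Let $N$ be closed of height at most $d$, and let $N'=\cl(N,\rho)$ for some $\rho\in Q$. Then either $N'$ has height at most $d$, or $(N,N')$ rises at some level $e>d$.
\end{lemma}

\begin{proof}
Let $e\geq d$ be the least integer such that the image of $\rho$ in $Q/N$ is conjugate into the image of $Q_e$. Without changing $N'$, we may assume that $\rho\in Q_e$. Then $N'$ is the closure of a subset of $Q_e$, so it has height at most $e$. If $e=d$, we are done.

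If $e>d$, then $Q/N=A*Q^{e-1}$, where $A=Q_{e-1}/(N\cap Q_{e-1})$ is locally indicable, and the image of $\rho$ is not conjugate into $A$. In particular, $N'\neq N$. By Lemma \ref{lem:frei}, the group $A$ embeds in $Q/N'$, which means that $N'\cap Q_{e-1}=N\cap Q_{e-1}$.
\end{proof}

The next definition records the fact that we have exactly two relators.

\begin{definition}
Let $N$ and $N'$ be closed subgroups of $Q$. We say that there is a \emph{step} $N\to N'$ if there are elements $\rho,\sigma\in Q$ such that
$$N'=\cl(N,\rho)\qquad\text{and}\qquad \tau N=\cl(N',\sigma).$$
\end{definition}

Applying a power of $\tau$ to a step gives a step. The following lemma is the heart of the paper.

\begin{lemma}\label{lem:key}
Suppose that $(M,N)$ rises at level $d$ and that $N\to N'$ is a step. Then either $(N,N')$ rises at some level $e>d$, or $N'=\tau M$.
\end{lemma}

\begin{proof}
Suppose that the first alternative fails. By Lemma \ref{lem:one}, the subgroup $N'$ has height at most $d$. We apply Lemma \ref{lem:one} again, this time to $\tau N=\cl(N',\sigma)$.

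If $\tau N$ had height at most $d$, then $N$ would have height at most $d-1$, and we would get $N=\nc{N\cap Q_{d-1}}=\nc{M\cap Q_{d-1}}=M$, a contradiction. Thus, $(N',\tau N)$ rises at a level greater than $d$, and so
$$N'\cap Q_d=\tau N\cap Q_d=\tau(N\cap Q_{d-1})=\tau(M\cap Q_{d-1})=\tau M\cap Q_d.$$
Since $N'$ and $\tau M$ both have height at most $d$, they are equal.
\end{proof}

\begin{definition}
A closed subgroup $N$ is \emph{terminal at level $d$} if it has height at most $d$ and there is no $\sigma\in Q$ such that $N=\cl(N\cap Q_{d-1},\sigma)$.
\end{definition}

\begin{lemma}\label{lem:terminal}
If $N$ is terminal at level $d$ and $N\to N'$ is a step, then $(N,N')$ rises at some level $e>d$.
\end{lemma}

\begin{proof}
If not, then $N'$ has height at most $d$ by Lemma \ref{lem:one}. Since $N'\subset\tau N$, it follows that $N'\subset\nc{\tau N\cap Q_d}$. Hence $\tau N=\cl(N',\sigma)=\cl(\tau N\cap Q_d,\sigma)$, and applying $\tau^{-1}$ contradicts the hypothesis.
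\end{proof}

\begin{proposition}\label{prop:persist}
Let $r$ be a pair in $Q$ such that $N=N_r(0,0)$ is terminal at level $d$. Then $Q_d/(N\cap Q_d)$ embeds in $\Gamma(r')$ for every pair $r'$ that is AC-equivalent to $r$ in $\Pi$.
\end{proposition}

\begin{proof}
Consider sequences $N=M_0,M_1,\dots,M_m$ of closed subgroups, with $m\geq0$, in which each $(M_{i-1},M_i)$ rises at a level $e_i$ and $d<e_1<\cdots<e_m$. Let $\mathcal C$ be the set of all subgroups $\tau^jM_m$, where $j\in\Z$ and $M_m$ is the last term of such a sequence. Since $M_m\cap Q_d=N\cap Q_d$, the group $Q_d/(N\cap Q_d)$ embeds in the quotient of $Q$ by any member of $\mathcal C$. It therefore suffices to show that $N_{r'}(0,0)\in\mathcal C$.

First, a step that starts in $\mathcal C$ ends in $\mathcal C$. After applying a power of $\tau$, such a step has the form $M_m\to N'$. If $m=0$, then $N'$ extends the sequence by Lemma \ref{lem:terminal}. If $m>0$, then by Lemma \ref{lem:key}, either $N'$ extends the sequence or $N'=\tau M_{m-1}$. In each case, $N'\in\mathcal C$.

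Next, for any pair $s$ in $Q$, we have $\tau N_s(a,b)=N_s(a+1,b+1)$. Taking $\rho$ and $\sigma$ to be $\tau^{a+1}s_1$ and $\tau^{b+1}s_2$, in either order, gives steps
$$N_s(a,b)\to N_s(a+1,b)\qquad\text{and}\qquad N_s(a,b)\to N_s(a,b+1).$$
Since $\mathcal C$ is invariant under $\tau^{\pm1}$, it follows that if one of the subgroups $N_s(a,b)$ lies in $\mathcal C$, then all of them do.

Finally, suppose that $s'$ is obtained from $s$ by one Andrews-Curtis move. If the move is a permutation, an inversion, or a multiplication, then $N_{s'}(0,0)=N_s(0,0)$. If it conjugates $s_1$ by $f\in\Pi$, then $N_{s'}(0,0)=N_s(\phi(f),0)$, and similarly for $s_2$. Since $N_r(0,0)\in\mathcal C$, induction on the number of moves completes the proof.
\end{proof}

\section{The examples}\label{sec:examples}

We first construct pairs to which Proposition \ref{prop:persist} applies, and then we realize them by R-links.

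\begin{definition}\label{def:template}
A pair of words $R_1,R_2\in F(x,y,z)$ is a \emph{template} for the group $K=\langle x,y,z\,|\,R_1,R_2\rangle$ if it satisfies the following conditions:
\begin{itemize}
\item $K$ is locally indicable;
\item $x$ and $y$ generate a subgroup of $K$ isomorphic to $\Z^2$; and
\item $z$ normally generates $K$.
\end{itemize}
Given a group $G$ and an element $u\in G$, the \emph{twisted pair} of the template is the pair $r$ in $G*F(x,y)$ with $r_i=R_i(x,y,u[x,y]u^{-1})$.
\end{definition}

The second condition implies that $[x,y]$ is a consequence of $R_1$ and $R_2$. The third says that $R_1(x,y,1)$ and $R_2(x,y,1)$ normally generate $F(x,y)$. It follows that the twisted pair has the same normal closure as $x$ and $y$: modulo $r$, we first have $[x,y]=1$, then $R_i(x,y,1)=1$, and so $x=y=1$.

\begin{proposition}\label{prop:twisted}
In the setting of Section \ref{sec:half}, let $r$ be the twisted pair of a template for $K$, and let $c_1=[x_1,y_1]$. Then
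\begin{equation}\label{eq:Gamma}
\Gamma(r)\cong B*\big(K*_{z=c_1}F_1\big)*Q^1,
\end{equation}
and $K$ embeds in $\Gamma(r')$ for every pair $r'$ that is AC-equivalent to $r$.
\end{proposition}

\begin{proof}
Let $c_j=[x_j,y_j]$, so that $\tau^jr_i=R_i(x_j,y_j,c_{j+1})$. Let $N$ be the normal closure in $Q$ of the elements $\tau^jr_i$ with $j\leq0$. Then $c_j\in N$ for all $j\leq0$. For $j\leq-1$, it follows that $R_i(x_j,y_j,1)\in N$, and hence $x_j,y_j\in N$. Conversely, $r_1$ and $r_2$ have $c_0$ as a consequence, so together with the $x_j$ and $y_j$ for $j\leq-1$ they have every $\tau^jr_i$ with $j\leq 0$ as a consequence. Therefore $Q/N=B*G_1*Q^1$, where
$$G_1=\langle x_0,y_0,x_1,y_1\,|\,R_1(x_0,y_0,c_1),\,R_2(x_0,y_0,c_1)\rangle=(K*F_1)/\nc{z^{-1}c_1}.$$
Here $x_0$ and $y_0$ are identified with $x,y\in K$. The element $z$ is nontrivial in the torsion-free group $K$, so $G_1$ is the amalgam in (\ref{eq:Gamma}). The word $z^{-1}c_1$ has length two in $K*F_1$, so it is not a proper power, and $G_1$ is locally indicable by Theorem \ref{thm:BH}. Thus, $N$ is closed. We conclude that $N=N_r(0,0)$, that (\ref{eq:Gamma}) holds, and that $N$ has height at most $1$.

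We claim that $N$ is terminal at level $1$. Let $\epsilon\colon Q\to\Z^2$ record the exponent sums of $x_0$ and $y_0$. The retraction $Q/N\to G_1$ sends an element $w\in Q_0$ to the word obtained by deleting all letters other than $x_0$ and $y_0$. These two letters generate a copy of $\Z^2$ in $G_1$, so $\epsilon(w)=0$ whenever $w\in N\cap Q_0$. Given any $\sigma\in Q$, choose a nonzero homomorphism $\lambda\colon\Z^2\to\Z$ that kills $\epsilon(\sigma)$. The kernel of $\lambda\circ\epsilon$ is closed, so it contains $\cl(N\cap Q_0,\sigma)$. On the other hand, it does not contain $N$, because $\epsilon(r_1)$ and $\epsilon(r_2)$ are the exponent sums of $R_1(x,y,1)$ and $R_2(x,y,1)$, which generate $\Z^2$. This proves the claim.

The subgroup $K$ of $Q/N$ is generated by $x_0$, $y_0$, and $c_1$, so it lies in $Q_1/(N\cap Q_1)$. The result now follows from Proposition \ref{prop:persist}.
\end{proof}

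For odd $q\geq3$, let $E_q$ be the exterior of the $(2,q)$--torus knot, and let
$$K_q=\pi_1(E_q)=\langle\alpha,\beta\,|\,\alpha^2=\beta^q\rangle.$$
This group is nonabelian, and it is locally indicable by Theorem \ref{thm:BH}. Its center is the infinite cyclic group generated by $\alpha^2$, and the quotient by the center is $\Z/2*\Z/q$. We will obtain a template for $K_q$ from a handle decomposition of $E_q$. The first ingredient is a well-known unknotting tunnel \cite{ms}; we include a proof.

\begin{lemma}\label{lem:tunnel}
Let $E$ be the exterior of a two-bridge knot $J$. There is a knot $\gamma$ in the interior of $E$, isotopic in $E$ to a meridian of $J$, and an arc $\delta$ from $\partial E$ to $\gamma$, such that the exterior of $\partial E\cup\delta\cup\gamma$ in $E$ is a genus two handlebody.
\end{lemma}

\begin{proof}
Let $B_+$ and $B_-$ be the balls of a two-bridge splitting, with $J\cap B_+=t_1\cup t_2$. Let $\gamma$ be a small meridian circle of $t_2$. Let $\delta$ be an unknotted arc from $t_1$ to $\gamma$ that crosses a disk separating $t_1$ from $t_2$ once. The exterior $U$ of $t_2$ in $B_+$ is a solid torus with core $\gamma$, and the exterior of $t_1\cup\delta\cup\gamma$ in $U$ is a collar on the twice-punctured torus $\partial U\setminus\partial t_1$.

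Hence, the exterior of $J\cup\delta\cup\gamma$ is diffeomorphic to the exterior of the arc $J\cap U'$ in the solid torus $U'=\overline{S^3\setminus U}$. This arc is the union of $t_2$ and the two lower bridges. It is boundary parallel, since disjoint bridge disks in $B_-$ can be joined by a rectangle running along $t_2$. Its exterior is therefore a genus two handlebody.
\end{proof}

\begin{lemma}\label{lem:V}
There is a genus three handlebody $V$, with disjoint curves $\rho_1$, $\rho_2$, $\mu$, and $a$ in $\partial V$, a knot $\gamma$ in the interior of $V$, and a properly embedded disk $P$, such that the following hold.
\begin{enumerate}
\item Attaching 2--handles to $V$ along $\rho_1$ and $\rho_2$ gives a manifold $E'\cong E_q$.
\item The curve $\mu$ is a meridian in $\partial E'$, and $\gamma$ is isotopic to $\mu$ in $E'$.
\item The curve $a$ bounds a disk $\Delta\subset\partial E'$.
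\item The disk $P$ misses $a$ and meets $\gamma$ transversely in one point.
\item For a point $p\in a$, the group $\pi_1(V,p)$ has a basis $x,y,z$ such that $a$ represents $[x,y]$, the knot $\gamma$ represents $z$ when it is joined to $p$ by an arc missing $P$, and $\rho_1$ and $\rho_2$ represent a template for $K_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:tunnel} to $E=E_q$, and let $T=\partial E$. A regular neighborhood $C$ of $T\cup\delta\cup\gamma$ is the union of a collar $T\times[0,1]$, where $T=T\times\{0\}$, a tube around $\delta$, and a solid torus around $\gamma$. Let $P$ be a meridian disk of this solid torus missing the tube. Let $\rho_1$ and $\rho_2$ bound a complete collection of disks for the handlebody $H=\overline{E\setminus C}$. Choose a small disk $D\subset T$ such that $D\times[0,1]$ misses the tube and the curves $\rho_i$, and let $T_0=\overline{T\setminus D}$.

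Removing $D\times[0,1]$ from $C$ leaves a genus three handlebody $V$. Let $E'$ be the union of $V$ with neighborhoods of the two disks in $H$. The rest of $E$ consists of two balls, $D\times[0,1]$ and the remainder of $H$, which meet in a disk. Thus, $E'$ is obtained from $E$ by removing a ball that meets $T$ in $D$, and $\partial E'=T_0\cup\Delta$ for a disk $\Delta$. Taking $a=\partial T_0$ and taking $\mu$ to be a meridian in the interior of $T_0$, we obtain (1)--(4).

For (5), let $x,y$ be a basis of $\pi_1(T_0,p)$ with $[x,y]=a$, and let $z$ be represented by $\gamma$. In $K_q$, the elements $x$ and $y$ generate the peripheral subgroup, which is isomorphic to $\Z^2$. The element $z$ is conjugate to a meridian or its inverse, so it normally generates.
\end{proof}

\begin{proposition}\label{prop:links}
Let $Y$ be a closed, connected, oriented three-manifold, and let $u\in\pi_1(Y)$. There is a null-homotopic, two-component R-link $L_q\subset Y$ with the following properties.
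\begin{enumerate}
\item There is an identification $\pi_1(Y_{L_q})=\pi_1(Y)*F(x,y)$, compatible with the maps to $\pi_1(Y)$, under which $r(L_q)$ is the twisted pair of a template for $K_q$.
\item The split union of $L_q$ with a 0--framed unknot is handleslide equivalent to the unlink.
\end{enumerate}
\end{proposition}

\begin{proof}
We build a handle decomposition of $Y\times I$, where $I=[0,1]$. With notation as in Lemma \ref{lem:V}, let
$$Z=(Y\times I)\,\natural\,(V\times I),$$
where the boundary sum is taken along a ball in $Y\times\{1\}$ and a small ball around $(p,\tfrac12)\in\partial V\times I$. Then $Z$ is obtained from $Y\times I$ by attaching three 1--handles, one of which has belt sphere $S=\partial(P\times I)$. We write $\partial_+$ for the boundary component other than $Y\times\{0\}$.

Let $h_1$ and $h_2$ be the products with $I$ of the 2--handles attached to $V$ along $\rho_1$ and $\rho_2$, so that
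$$Z\cup h_1\cup h_2=(Y\times I)\,\natural\,(E'\times I).$$
Next, let $\omega\subset\partial_+Z$ be the following arc. It starts on $\gamma\times\{1\}$, runs in $V\times\{1\}$ to $(p,1)$ along the arc from Lemma \ref{lem:V}(5), and descends $\{p\}\times[\tfrac14,1]$ to $a\times\{\tfrac14\}$, except that at height $\tfrac12$ it makes a detour through the summand $Y$ along a loop representing $u$. Let $\gamma'$ be a band sum of $\gamma\times\{1\}$ and $a\times\{\tfrac14\}$ along $\omega$. Adding a half twist to the band if necessary, we may assume that $\gamma'$ represents
$$z\cdot u[x,y]^{-1}u^{-1}\in\pi_1(Y)*F(x,y,z).$$
The knot $\gamma'$ misses the attaching regions of $h_1$ and $h_2$, and it meets $S$ transversely in one point.

In $\partial_+(Z\cup h_1\cup h_2)$, the curve $a\times\{\tfrac14\}$ bounds the disk $\Delta\times\{\tfrac14\}$, whose interior misses $\gamma\times\{1\}$ and the band. Therefore $\gamma'$ is isotopic in this three-manifold to $\gamma\times\{1\}$, and hence to $\mu\times\{\tfrac12\}$. Give $\gamma'$ the framing that corresponds to the product framing on $\mu\times\{\tfrac12\}$, and attach a 2--handle $h_3$ along it. Attaching a 2--handle to $E'$ along $\mu$ gives a three-ball, so
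$$W=Z\cup h_1\cup h_2\cup h_3\cong(Y\times I)\,\natural\,(B^3\times I)\cong Y\times I.$$
Let $L_q\subset\partial_+W=Y$ be the framed link formed by the belt circles of $h_1$ and $h_2$. It is null-homotopic, because the belt circles bound disks in $W$.

Now attach $h_3$ before $h_1$ and $h_2$. Surgery on $L_q$ yields $\partial_+(Z\cup h_3)$, and the dual link consists of the attaching circles of $h_1$ and $h_2$. Since $\gamma'$ meets $S$ once, $h_3$ cancels a 1--handle. Thus, $\partial_+(Z\cup h_3)\cong Y\#(\#^2(S^1\times S^2))$, and $L_q$ is an R-link. The fundamental group of this manifold is obtained from $\pi_1(Y)*F(x,y,z)$ by setting $z=u[x,y]u^{-1}$, which proves (1).

For (2), let $\widehat L\subset Y$ consist of the belt circles of all three 2--handles. Slides of the 2--handles change $\widehat L$ by handleslides. First, slide $h_1$ and $h_2$ over $h_3$ until their attaching circles miss $S$. This is an isotopy in $\partial_+(Z\cup h_3)$, so it does not change $L_q$. The part of $S$ outside the attaching region of $h_3$ is then a disk that exhibits the third belt circle as a split 0--framed unknot. Hence, $\widehat L$ is handleslide equivalent to the split union in (2).

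Alternatively, slide $h_3$ over $h_1$ and $h_2$ until it is attached along $\mu\times\{\tfrac12\}$. All three handles are then products with $I$, and $\rho_1,\rho_2,\mu\subset\partial V$ form a Heegaard diagram of $S^3$. Every Heegaard splitting of $S^3$ is standard by Waldhausen's Theorem \cite{waldhausen}. Thus, after slides in $\partial V$, the three curves are dual to a complete collection of disks for $V$. As in the previous paragraph, the corresponding belt spheres give disjoint disks showing that the belt circles form an unlink.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We begin with the explicit presentation.

\begin{proof}[Proof of Theorem \ref{thm:AC}]
Let $R_1=(x^2z)^2y^{-1}$ and $R_2=(xz)^3y^{-1}$, with $z$ a free generator. In terms of $\alpha=x^2z$ and $\beta=xz$, these relators say that $y=\alpha^2=\beta^3$, so they present $K_3$. The element $y$ generates the center, and $x=\alpha\beta^{-1}$ has infinite order modulo the center, so $x$ and $y$ generate a copy of $\Z^2$. Setting $z=1$ gives $x^4=y=x^3$, which kills the group. Thus, $R_1,R_2$ is a template for $K_3$.

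The relators in the theorem form the twisted pair $r$ for $G=\langle u\rangle$, so they present $\Z$. If Andrews-Curtis moves and automorphisms took $r$ to $(x,y)$, then $r$ would be AC-equivalent to a primitive pair $r'$. By Proposition \ref{prop:twisted} and Lemma \ref{lem:prim}, the group $K_3$ would embed in the free group $F(u,x,y)$. This is impossible, since $K_3$ contains $\Z^2$.
\end{proof}

One more lemma is needed to distinguish the links from each other.

\begin{lemma}\label{lem:pq}
Let $p$ and $q$ be odd primes, and let $r$ be the twisted pair of a template for $K_q$. If $K_p$ embeds in $\Gamma(r)$, then $p=q$.
\end{lemma}

\begin{proof}
By (\ref{eq:Gamma}), we have $\Gamma(r)=K_q*_{\langle c_1\rangle}A$, where $A=B*F_1*Q^1$. Centralizers of nontrivial elements of $A$ are abelian. The subgroup $\langle c_1\rangle$ is maximal cyclic in the free factor $F_1$, so it is malnormal in $A$. Consequently, in the Bass-Serre tree of the amalgam, no nontrivial element fixes two edges at a vertex of type $A$.

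Let $h$ generate the center of $K_p$. If $h$ had an axis, then $K_p$ would act faithfully on this line, which is impossible for a torsion-free, noncyclic group. Thus, $h$ fixes a nonempty subtree, and $K_p$ preserves it. This subtree either is a single vertex of type $A$ or contains exactly one vertex of type $K_q$, so $K_p$ fixes a vertex. Since $K_p$ does not embed in $A$, we may assume that $K_p\subset K_q$.

Centralizers of nontrivial elements of $\Z/2*\Z/q$ are cyclic, so centralizers of noncentral elements of $K_q$ are abelian. It follows that $h$ is central in $K_q$, and that $K_p$ meets the center of $K_q$ exactly in $\langle h\rangle$. Hence, $\Z/2*\Z/p$ embeds in $\Z/2*\Z/q$, and so $p=q$.
\end{proof}

\begin{reptheorem}{thm:main}
Let $Y$ be a closed, connected, oriented three-manifold with $b_1(Y)>0$. Then $Y$ contains two-component R-links $L_q$, indexed by the odd primes $q$, with the following properties.
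\begin{enumerate}
\item No $L_q$ is handleslide equivalent to the unlink, and no two are handleslide equivalent to each other.
\item The split union of $L_q$ with one 0--framed unknot is handleslide equivalent to the three-component unlink.
\end{enumerate}
\end{reptheorem}

\begin{proof}
Choose a surjection $\phi\colon\pi_1(Y)\to\Z$ and an element $u$ with $\phi(u)=1$. Let $L_q$ be the link given by Proposition \ref{prop:links}, so that (2) holds. Let $G=\overline{\pi_1(Y)}$. Then $\overline{\pi_1(Y_{L_q})}$ is the group $\Pi=G*F(x,y)$ of Section \ref{sec:half}, and the image $r^q$ of $r(L_q)$ in $\Pi$ is the twisted pair of a template for $K_q$.

Suppose that $L_q$ is handleslide equivalent to the unlink. By Lemma \ref{lem:slides}, the pair $r^q$ is AC-equivalent to a primitive pair. By Proposition \ref{prop:twisted} and Lemma \ref{lem:prim}, the group $K_q$ embeds in $\Pi$. But $K_q$ is nonabelian with nontrivial center, while nontrivial elements of $\Pi$ have abelian centralizers. This is a contradiction.

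Now suppose that $L_p$ is handleslide equivalent to $L_q$. By Lemma \ref{lem:slides}, there is an automorphism of $\Pi$ that preserves $\phi$ and takes $r^q$ to a pair $r'$ that is AC-equivalent to $r^p$. Then $\Gamma(r^q)\cong\Gamma(r')$, and this group contains $K_p$ by Proposition \ref{prop:twisted}. By Lemma \ref{lem:pq}, we have $p=q$.
\end{proof}

\begin{remark}
View $S^1\times S^2$ as 0--surgery on an unknot $U\subset S^3$. Then $U\cup L_q$ is a three-component R-link in $S^3$, and it cannot be converted to the unlink by handleslides unless $U$ is slid over another component. For two-component R-links with an unknotted component $U$, slides over $U$ always suffice, by \cite[Theorem 5.1]{msz}.
\end{remark}

\section{Applications to trisections}\label{sec:tri}

In this section, we prove Corollary \ref{coro:tri} and pose some questions. We use the terminology of \cite{gk,msz}. A $(g;k_1,k_2,k_3)$--trisection decomposes a closed four-manifold into 1--handlebodies $X_i$ of genus $k_i$, which meet pairwise in the genus $g$ handlebodies $H_\beta=X_1\cap X_2$, $H_\gamma=X_2\cap X_3$, and $H_\alpha=X_3\cap X_1$. It is \emph{standard} if it has a diagram $(\alpha,\beta,\gamma)$ in which each pair of cut systems is a standard Heegaard diagram. A \emph{2--stabilization} is a connected sum with the $(1;0,1,0)$--trisection of $S^4$.

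A trisection does not determine a unique framed link, so we need to know that the choice does not affect the Andrews-Curtis class. The proof uses Stallings folds \cite{stallings}. It also uses Magnus's theorem that two elements of a free group with the same normal closure are conjugate up to inversion \cite[Proposition II.5.8]{ls}.

\begin{lemma}\label{lem:fold}
Two primitive pairs in a finitely generated free group that have the same normal closure are AC-equivalent.
\end{lemma}

\begin{proof}
Let $l=(l_1,l_2)$ and $l'=(l_1',l_2')$ be the pairs, and let $S\cup\{l_1,l_2\}$ be a basis. Consider finite, connected, based graphs $\Theta$ in which each edge is either \emph{null} or oriented and labeled by an element of $S$. A \emph{reduction} collapses a null edge, or identifies two distinct edges that have the same label and either the same initial vertex or the same terminal vertex. A reduction is surjective on $\pi_1$. Either it is an isomorphism, or it lowers the rank by one and its kernel is normally generated by one loop.

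Given a maximal sequence of reductions of $\Theta$, record, for each one that lowers the rank, an element of $\pi_1(\Theta)$ mapping to a normal generator of its kernel. By Magnus's theorem, the sequence determines the recorded tuple up to AC-equivalence.

We claim that this class does not depend on the sequence. We induct on the number of edges, so it suffices to compare two choices for the first reduction. Following each by the image of the other, if that image is still a reduction, gives two routes to the same quotient of $\Theta$. If the rank drops by at most one, the two routes record equivalent tuples by Magnus's theorem. If it drops by two, then both choices lower the rank of $\Theta$, and the two routes record the same two loops in opposite orders. The claim follows by induction.

Extend $l'$ to a basis, and let $\Theta_0$ be a wedge of subdivided circles spelling its elements in the letters $S\cup\{l_1,l_2\}$. There is a sequence of folds $\Theta_0\to\cdots\to\Theta_n$, each a homotopy equivalence, that ends at the rose on $S\cup\{l_1,l_2\}$. Declare the edges labeled $l_1$ or $l_2$ to be null. Then all of the $\Theta_j$ have the same class. Indeed, a fold of edges labeled in $S$ is a reduction. For a fold of two null edges, collapsing both of them in $\Theta_j$ gives the same graph as collapsing their image in $\Theta_{j+1}$, and the rank drops by at most one, so Magnus's theorem applies again.

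The class of $\Theta_n$ is that of $l$. In $\Theta_0$, the circle spelling $l_i'$ is trivial in $F(S)$, so reductions within that circle turn it into a tree and record $l_i'$. The rank is then $|S|$, and it cannot drop further. Thus, the class of $\Theta_0$ is that of $l'$.
\end{proof}

\begin{repcorollary}{coro:tri}
For every $k\geq1$, the manifold $\#^k(S^1\times S^3)$ admits a trisection $\T$ such that neither $\T$ nor any trisection obtained from $\T$ by 2--stabilizations is standard.
\end{repcorollary}

\begin{proof}
Let $L=L_q\subset Y=\#^k(S^1\times S^2)$. Cap off the two ends of the trace of $L$ with 1--handlebodies $X_1$ and $X_3$, of genus $k$ and $k+2$, to obtain a closed four-manifold $X$. By the proof of Proposition \ref{prop:links}, the union of the trace and $X_3$ is a 1--handlebody of genus $k$. Hence, $X\cong\#^k(S^1\times S^3)$ by \cite{lp}.

By \cite[Proposition 4.2]{msz}, a Heegaard splitting of the exterior of $L$ in which one side is a handlebody induces a $(g;k,g-2,k+2)$--trisection $\T$ of $X$. In this trisection, $H_\gamma$ is obtained from $H_\beta$ by surgery on $L$, and $X_2$ is the trace of that surgery. The dual link $L^*$ is part of a spine of $H_\gamma$. Thus, there is a primitive pair $l$ in $\pi_1(H_\gamma)$ that normally generates the kernel of $\pi_1(H_\gamma)\to\pi_1(X_2)$ and maps to $r(L)$ in $\pi_1(X_3)=\pi_1(Y_L)$, up to conjugation of its entries. A 2--stabilization adds a free generator to $\pi_1(H_\gamma)$ that survives in $X_2$ and dies in $X_3$, so such a pair $l$ still exists after any number of 2--stabilizations.

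Suppose that one of these trisections has a standard diagram, and consider the basis of $\pi_1(H_\gamma)$ dual to its $\gamma$ curves. Each $\alpha$ or $\beta$ curve is trivial in $\pi_1(H_\gamma)$ or is conjugate to a basis element or its inverse. Therefore, the kernels of the maps to $\pi_1(X_2)$ and to $\pi_1(X_3)$ are both normally generated by subsets of this basis. The first subset is a primitive pair $l'$, which is AC-equivalent to $l$ by Lemma \ref{lem:fold}.

It follows that $r(L)$ is AC-equivalent to the image of $l'$ in $\pi_1(X_3)$. The entries of $r(L)$ are linearly independent in homology, so neither entry of $l'$ dies in $\pi_1(X_3)$, and the image of $l'$ is primitive. This was ruled out in the proof of Theorem \ref{thm:main}.
\end{proof}

Our argument uses a homomorphism to $\Z$ that kills the relators, which is why it does not apply to $S^3$. However, the presentation in Theorem \ref{thm:AC} has natural analogues for the trivial group, obtained by replacing $u$ with a word in $x$ and $y$.

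\begin{question}
For $w\in F(x,y)$, let $z=w[x,y]w^{-1}$. Is there a word $w$ for which the presentation $\langle x,y\,|\,(x^2z)^2y^{-1},\ (xz)^3y^{-1}\rangle$ of the trivial group is not Andrews-Curtis trivial?
\end{question}

Each of these presentations becomes trivial once $z$ is adjoined as a third generator together with its defining relator. The argument also depends on there being exactly two relators, and Theorem \ref{thm:main}(2) shows that its conclusion can fail when a third is added.

\begin{question}
Is there an R-link in $S^1\times S^2$ whose split union with any unlink fails to be handleslide equivalent to an unlink?
\end{question}

\end{document}
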